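\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddc}{dd^c}
\newcommand{\olog}{\omega_{\log}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Energy and growth of Hermite--Einstein metrics]{Energy and growth of Hermite--Einstein metrics on normal K\"ahler spaces}
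\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Setting and main results}

\subsection{Abstract}
A stable reflexive sheaf $\cF$ on a compact normal K\"ahler space $X$ carries a Hermite--Einstein metric with finite energy and polynomial growth, by Cao, Graf, Naumann, P\u aun, Peternell and Wu \cite{C+}. We replace these bounds by exact values, with no restriction on the dimension or on the singularities of $X$.
\smallskip

\noindent$\bullet$ We extend $\cF$ to a vector bundle on an orbifold modification of $X$, numerically flat on the fibres outside a set of codimension three. This defines rational second Chern classes for $\cF$. See Section 2.
\smallskip

\noindent$\bullet$ We show that the second Chern form of \emph{every} metric with square integrable curvature is a closed current representing this class. This gives the energy of the Hermite--Einstein metric. The same extension gives its growth exponents in codimension two. See Sections 3--5.
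\smallskip

\noindent$\bullet$ When $X$ is projective, we identify the energy with the discriminant recently introduced by Langer. That invariant is therefore rational, and the infimum which characterises it is attained. See Section 6.

\subsection{Models of a reflexive sheaf}
Let $(X,\omega)$ be a connected compact normal K\"ahler space of dimension $n\geq 2$. The local potentials of $\omega$ are restrictions of smooth strictly psh functions under local embeddings in $\CC^N$. Let $\cF$ be a reflexive sheaf of rank $r$, let $Z$ be the union of the singular loci of $X$ and $\cF$, and put $X_0=X\setminus Z$. A \emph{metric on $\cF$} is a smooth Hermitian metric $h$ on $\cF|_{X_0}$. We write $\ddc=\frac{i}{2\pi}\partial\dbar$, we denote by $\Theta_h$ the Chern curvature multiplied by $\frac{i}{2\pi}$, and by $\Theta_h^\circ$ its trace-free part. Thus
\[
c_1(h)=\Tr\Theta_h,\qquad \ch_2(h)=\tfrac12\Tr\Theta_h^2,\qquad
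\Delta(h)=c_1(h)^2-2r\ch_2(h)=-r\Tr(\Theta_h^\circ)^2 .
\]
The metric has \emph{finite energy} if $\int_{X_0}|\Theta_h|^2\omega^n<\infty$.
\smallskip

A \emph{model} of $\cF$ consists of the following data.
\begin{itemize}
\item A holomorphic map $f:Y\to X$ from a compact complex orbifold, which is an isomorphism over $X_0$, such that $f^{-1}(Z)$ is a divisor $(y_1\cdots y_k=0)$ in suitable charts.
\item An orbifold vector bundle $E$ on $Y$, and an isomorphism $E\simeq f^\star\cF$ over $X_0$ which is meromorphic along $f^{-1}(Z)$.
\item A function $t\geq3$ on $X_0$, equal in charts to $-\sum_{j\leq k} b_j\log|y_j|^2$ plus a smooth function, with $b_j>0$, such that for some constant $C_0$ the form
\begin{equation}\label{omY}
\omega_Y:=C_0\,\omega-\ddc t
\end{equation}
extends to an orbifold K\"ahler form on $Y$.
\end{itemize}
We always fix a smooth orbifold metric $h_E$ on $E$. For example, Rossi's desingularisation of $\cF$ gives a model. On it one may take for $h_E$ the reference metric $h_{\cF,0}$ of \cite{C+}, which is glued from the quotient metrics of local surjections $\cO^q\to\cF$. The function $t$ plays the role of $-\phi_Z$ in that paper.
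\smallskip

Fix a resolution $\pi:\wh X\to X$, composed of blow-ups over $X_{\rm sing}$, on which the ideal of $X_{\rm sing}$ becomes invertible with simple normal crossing support $D=\sum D_i$. Let $Y_m$ be the orbifold obtained from $\wh X$ by extracting $m$-th roots of the local equations of the $D_i$. Let $\cD_i=\frac1mD_i$ be its reduced divisors. We call a model \emph{flat, of level $m$}, if there is an analytic set $W\subset Z$ with $\dim W\leq n-3$ such that the following hold over $X\setminus W$.
\begin{enumerate}
\item[(F1)] $Y=Y_m$, the set $Z=X_{\rm sing}$ is smooth of dimension $n-2$ or empty, and the strata of $D$ are submersive over it.
\item[(F2)] Locally over $Z$, each $E|_{\cD_i}$ has a filtration by holomorphic subbundles whose quotients carry smooth metrics that are flat on the fibres of $\cD_i\to Z$.
\end{enumerate}
These fibres are curves. Property (F2) passes to $E^\star$, $\det E$ and $\End E$. If $n=2$, then $W$ is empty.

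\begin{thm}\label{model}
There is an integer $m$, depending only on $X$ and $r$, such that every reflexive sheaf $\cF$ of rank $r$ has a flat model of level $m$. The classes
\[
\ch_2(\cF):=f_\star\big(\ch_2(E)\cap[Y]\big),\qquad \Delta(\cF):=f_\star\big(\Delta(E)\cap[Y]\big)
\]
in $H_{2n-4}(X,\Q)$ do not depend on the flat model, and $m^2\Delta(\cF)$ is integral.
\end{thm}

\subsection{Hermite--Einstein metrics}
Assume that $\cF$ is $\omega$-stable. By \cite[Theorem 1.2]{C+} it has a Hermite--Einstein metric $h=h_{\cF,0}\exp(s)$ of finite energy, such that
\[
C^{-1}e^{-Nt}\leq\exp(s)\leq C,\qquad \int_{X_0}t^{-1}|D's|^2\omega^n<\infty
\]
for some constants $C,N$. We sharpen these three conclusions as follows.

\begin{thm}\label{HE}
Let $h$ be this metric and let $(Y,E)$ be a flat model of $\cF$.
\begin{enumerate}
\item[\rm(i)] The forms $\ch_2(h)$ and $\Delta(h)$ define closed currents on $X$, and
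\[
\int_{X_0}|\Theta_h^\circ|^2\,\omega^n=\frac{n(n-1)}{r}\,\Delta(\cF)\cdot[\omega]^{n-2}.
\]
\item[\rm(ii)] Every point of $X\setminus W$ has a neighbourhood on which, for some $C>0$,
\[
e^{-C(\log t)^2}h_E\leq h\leq e^{C(\log t)^2}h_E .
\]
\item[\rm(iii)] We have $\int_{X_0}t^k|D's|^2\omega^n<\infty$ for every $k\geq0$.
\end{enumerate}
\end{thm}

Forms are normed so that $|\omega|^2=n$. By (ii), near a general point of a divisor $D_i=(z=0)$ with $\dim\pi(D_i)=n-2$, the eigenvalues of $\exp(s)$ are $|z|^{2\nu_j+o(1)}$. Here the $\nu_j\in\frac1m\Z$ are the elementary divisors of $\pi^\star\cF/{\rm Tor}$ relative to $E$. So the exponents are rational and do not depend on $\omega$.

Theorem \ref{HE} follows from a statement in which stability plays no role.

\begin{thm}\label{CW}
Let $\cF$ be any reflexive sheaf, $(Y,E)$ a flat model, and $h$ any metric of finite energy on $\cF$. Then there is a $(1,1)$-form $B$ with coefficients in $L^1(X_0,\omega)$ such that
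\begin{equation}\label{main}
\ch_2(h)=f_\star\ch_2(h_E)-\ddc B
\end{equation}
as currents on $X$. The same holds for $c_1^2$ and for $\Delta$. If in addition $|\Lambda_\omega\Theta_h|$ is bounded, then $h$ satisfies {\rm(ii)} and {\rm(iii)} of Theorem \ref{HE}.
\end{thm}

No growth condition is imposed on $h$. Remarks 1.7 and 1.8 of \cite{C+} ask, for klt spaces, whether $\Delta(h)$ is closed in all dimensions and whether the functional it induces depends on $h$. By \eqref{main}, on every normal space it is closed and its values on closed forms do not depend on $h$.

\begin{cor}\label{appl}
Let $\cF$ be a reflexive sheaf on $X$.
\begin{enumerate}
\item If $\cF$ is stable, then $\Delta(\cF)\cdot[\omega]^{n-2}\geq0$. Equality holds if and only if $\cF|_{X_0}$ has a projectively flat Hermitian metric.
\item If $X$ has quotient singularities in codimension two, then $\ch_2(\cF)$ and $\Delta(\cF)$ are the orbifold classes of \cite{GK}.
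\item If $X$ is projective, then $\Delta(\cF)$ induces Langer's discriminant \cite{La}. The latter is therefore rational, and the infimum in \cite[Theorem 0.4]{La} is attained, by one alteration and one bundle for all polarisations.
\end{enumerate}
\end{cor}

\noindent The closest earlier results are the following.
\begin{enumerate}
\item \emph{Arbitrary normal spaces.} Chen \cite{Ch} also constructs Hermite--Einstein metrics, and bounds their energy from above by the discriminants of extensions of $\cF$ to resolutions. Theorem \ref{HE}(i) is an equality.
\item \emph{Quotient singularities in codimension two.} Here the Bogomolov--Gieseker inequality and its equality case are known; see \cite{FO}, \cite{GP} and their references. Guenancia and P\u aun \cite{GP} prove closedness and the Chern--Weil formula in this setting. Their base metric is of orbifold type away from the non-quotient locus, and their metrics on $\cF$ have bounded mean curvature and polynomial growth. The proof uses local uniformisations, which do not exist for general normal singularities.
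\item \emph{Projective varieties.} Langer \cite{La} defines a real-valued discriminant and characterises it as an infimum over alterations. He minimises an Euler characteristic on covers of growing ramification, and obtains extensions that are asymptotically semistable on the exceptional curves. Section 2 uses the same variational idea, which descends from Langton's elementary transformations. Compare also the optimal extensions along a single valuation in \cite{CS}, \cite{Ha}. The new point is that the optimum is reached at a finite level.
\end{enumerate}

The proof of Theorem \ref{CW} runs as follows. Flatness yields a Finsler metric on $E$ that is almost psh and almost equivalent to $h_E$ (Section 4). Comparing $h$ with it, we bound $\log(h_E^{-1}h)$ by a function that satisfies a Rellich inequality (Section 3). This is just enough to show that the Bott--Chern form has no residue in codimension two (Section 5).

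\tableofcontents

\section{Construction of flat models}

\subsection{An upper bound for the second Chern character}
Let $p:V\to X$ be a projective, surjective, generically finite morphism from a compact manifold. Let $S\subset X$ be an irreducible analytic set of dimension $n-2$. Let $(D_i)_{i\in I}$ be the prime divisors of $V$ with image $S$, and assume that they are smooth.

For a homology class $c$ of degree $2n-4$ carried by these divisors, define $\deg c$ by $p_\star c=(\deg c)[S]$. If $Q$ is a coherent sheaf on $D_i$, then $\deg Q:=\deg c_1(Q)$ is its degree on a general fibre of $D_i\to S$. Riemann--Roch for the inclusion $\iota:D_i\to V$ gives
\begin{equation}\label{GRR}
\deg\ch_2(\iota_\star Q)=\deg Q-\tfrac12\rk Q\cdot\deg D_i^2 .
\end{equation}
The matrix $(\deg D_i\cdot D_j)$ is negative definite, since it is computed by contracted curves on a general surface transversal to $S$. So there is a divisor $A=\sum_{i\in I}a_iD_i$ with all $a_i>0$ and $\deg A\cdot D_i<0$ for all $i$.

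Let $G^0$ be a reflexive sheaf on $V$. A \emph{modification of $G^0$ over $S$} is a reflexive sheaf $G$ with $G^0(-kA)\subset G\subset G^0(kA)$ for some $k$. We put
\[
q(G):=\deg\big(\ch_2(G)-\ch_2(G^0)\big)\in\tfrac12\Z .
\]

\begin{lemma}\label{bound}
Suppose that the Harder--Narasimhan slopes of $G^0$ on the components of the general fibres of the maps $D_i\to S$ lie in $[-b,b]$. Then $q(G)\leq C\rk G^0$ for all modifications $G$ over $S$, where $C$ depends only on $p$, $S$ and $b$.
\end{lemma}

\begin{proof}
Choose divisors $A_0=0$, $A_{k+1}=A_k+D_{i(k)}$, with $i(k)$ periodic, which pass through all the multiples of $A$. Then $\deg A_k\cdot D_i\leq C-ck$ for some $c>0$. Put $G'=G\cap G^0$.

The sheaves $G\cap G^0(A_k)$ increase from $G'$ to $G$. The $k$-th quotient $Q_k$ is a subsheaf of $G^0(A_{k+1})|_{D_{i(k)}}$. By \eqref{GRR},
\[
\deg\ch_2(\iota_\star Q_k)\leq(C-ck)\rk Q_k.
\]
The sheaves $G'+G^0(-A_k)$ decrease from $G^0$ to $G'$. The $k$-th quotient $Q'_k$ is a quotient of $G^0(-A_k)|_{D_{i(k)}}$, so
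\[
\deg\ch_2(\iota_\star Q'_k)\geq(ck-C)\rk Q'_k.
\]
Hence $q(G)\leq2\rk G^0\sum_k\max(C-ck,0)$.
\end{proof}

\subsection{Maximising over all levels}
Now take $V=\wh X$ and $G^0=(\pi^\star\cF)^{\star\star}$, and let $S$ be a component of $X_{\rm sing}$ of dimension $n-2$. We allow modifications of any level $m$, that is, reflexive orbifold sheaves $G$ on $Y_m$ lying between some $G^0(-kA)$ and $G^0(kA)$. We identify $G$ with its pull-backs to the $Y_{mm'}$. Analytic sets of codimension three do not affect cohomology in degrees $\leq4$, so we may discard them when computing $\ch_2$.

We recall the parabolic description of such sheaves. Let $L$ be a modification of level one. For each $i$ choose an increasing flag of saturated subsheaves of $L|_{D_i}$, with quotients $L_{i1},L_{i2},\dots$ of ranks $r_{ik}>0$. Choose also a rational point $a$ of the polytope
\[
\Pi=\{\,1\geq a_{i1}\geq a_{i2}\geq\dots\geq0\ \text{ for all } i\,\}.
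\]
Outside codimension three, at most two divisors $D_i=(z_i=0)$ meet, and $L$ has local frames $(e_\alpha)$ adapted to their flags. Say that $e_\alpha$ belongs to the step $k(i,\alpha)$ of the $i$-th flag. Then the sections $\prod_iz_i^{-a_{i,k(i,\alpha)}}e_\alpha$ generate a modification $G_a$, whose level is a common denominator of $a$. Every modification arises in this way, with $1>a_{i1}>a_{i2}>\cdots$: take for $L$ the invariant sections, and use frames of eigenvectors of the local groups.

The parabolic Chern character formula \cite[\S3.1]{Mo}, \cite{Ta} reads
\begin{equation}\label{par}
\begin{split}
q(G_a)=q(L)&+\sum_{i,k}a_{ik}\deg L_{ik}+\frac12\sum_{i,k}a_{ik}^2\,r_{ik}\deg D_i^2\\
&+\sum_{i<j}\sum_{\Gamma}\sum_{k,l}a_{ik}\,a_{jl}\,r^\Gamma_{kl}\deg\Gamma .
\end{split}
\end{equation}
Here $\Gamma$ runs through the components of $D_i\cap D_j$, and $r^\Gamma_{kl}$ is the number of indices $\alpha$ with $k(i,\alpha)=k$ and $k(j,\alpha)=l$ along $\Gamma$. The formula is valid at all rational points of the closed polytope. One obtains it by raising the weights in steps of $1/m$ and applying \eqref{GRR} on $Y_m$.

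\begin{lemma}\label{max}
There is an integer $m$, depending only on $\wh X$ and $r$, such that the supremum of $q$ over the modifications of all levels is attained at level $m$.
\end{lemma}

\begin{proof}
Fix $L$ and the flags, and regard \eqref{par} as a polynomial on $\Pi$. Its linear part and its Hessian have integer coefficients. Moreover $\Pi$ and the Hessian belong to a finite list that depends only on $\wh X$ and $r$.

Among the points where the polynomial is maximal, choose one in an open face of least dimension. The Hessian along this face is negative semidefinite. It is nondegenerate, since otherwise we could move along its kernel to a smaller face without changing the value. A face is defined by equating some weights to each other, to $0$ or to $1$. So our point is a vertex, or the solution of a linear system with integer right-hand side and with an invertible integer matrix from a finite list. Let $m$ be a common multiple of the determinants. We have shown that every value of $q$ is bounded above by a value taken at level $m$.

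The values at level $m$ lie in $\frac1{2m^2}\Z$, so it remains to see that $q$ is bounded above. On each $\Pi$ it is the sum of an affine function and a uniformly bounded one. Its maximum thus exceeds its maximum over the vertices by at most a uniform constant. The vertices are modifications of level one, and Lemma \ref{bound} applies to them.
\end{proof}

\begin{lemma}\label{flat}
A maximiser $G$ satisfies {\rm(F2)} over a dense Zariski open subset of $S$.
\end{lemma}

\begin{proof}
Write $G=G_a$ with $1>a_{i1}>a_{i2}>\cdots$, and fix $i$. Under the generic isotropy group, $G|_{\cD_i}$ splits into summands $G_{ik}$. The summand $G_{ik}$ is the sheaf $L_{ik}$, with the parabolic structure induced along the $D_i\cap D_j$, twisted by $\cO(a_{ik}D_i)$.

Let $K\subset L_{ik}$ be saturated. Insert its preimage in the $i$-th flag, and give $K$ the weight $a_{ik}+\delta$, where $\delta>0$ is small and rational. By \eqref{par}, $q$ changes by
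\[
\delta\Big(\deg K+a_{ik}\rk K\deg D_i^2+\sum_{j\neq i}\sum_{\Gamma,l}a_{jl}\,r_l^\Gamma(K)\deg\Gamma\Big)+O(\delta^2),
\]
where the $r_l^\Gamma(K)$ are the ranks of the graded pieces induced on $K|_\Gamma$. The bracket is the degree, on a general fibre, of the subsheaf of $G_{ik}$ defined by $K$. By maximality it is $\leq0$. Comparing $G$ with $G(\pm\delta D_i)$ shows that $G|_{\cD_i}$ has degree zero on the fibres. Hence each $G_{ik}$ has degree zero, and has no subsheaf of positive degree.

Let $D_i\to S_i\to S$ be the Stein factorisation. Consider flags of subbundles of $L_{ik}$ on the general fibres over $S_i$. Prescribe their numerical type: ranks, degrees, and dimensions of intersection with the parabolic flags. They form a constructible subset of a relative flag Quot space, which is projective over $S_i$. Only finitely many types have all parabolic degrees $\geq0$. So the Harder--Narasimhan type of $G_{ik}$ is constant over a dense Zariski open subset of $S_i$. By uniqueness, the maximal destabilising subbundles give a meromorphic section of the Quot space, and hence come from a coherent subsheaf of $L_{ik}$. The previous paragraph then shows that $G_{ik}$ is semistable on the general fibre.

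Take the greatest length of a flag with quotients of degree zero on the general fibre. The quotients of such a flag are stable. For some numerical type, the space of these flags dominates $S_i$. By generic smoothness it has local holomorphic sections near every point of a dense Zariski open set. These sections give local filtrations of $G_{ik}$ whose quotients are stable of degree zero on each fibre. By the theorem of Mehta and Seshadri \cite{MS}, a stable orbifold bundle of degree zero on a curve has a flat Hermitian metric, unique up to a constant. Since stable bundles are simple, the implicit function theorem allows us to choose it smoothly in the parameter.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
Different components $S$ involve disjoint sets of prime divisors. Performing all the maximising modifications, we get a reflexive sheaf $G$ on $Y_m$. It satisfies (F1) and (F2) outside an analytic set $W$ of dimension $\leq n-3$. The locus where $G$ is not locally free has codimension at least three, and we include its image in $W$.

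Apply functorial principalisation, with boundary $\sum\cD_i$, to the $r$-th Fitting ideal of $G$. This procedure commutes with local isomorphisms, so it yields an orbifold $Y\to Y_m$. The pull-back of $G$ modulo torsion is a vector bundle $E$ on $Y$.

To obtain $-t$, start with $\log|\sigma|^2$, where $\sigma$ cuts out a $\pi$-antiample divisor supported on $D$ and is suitably metrised. Add a small multiple of $\sum|\sigma_{D_i}|^{2/m}$. Then add a small multiple of the analogous logarithm for $Y\to Y_m$, and a constant. This produces a flat model.

For uniqueness, let $E,E'$ be two flat models. Two resolutions are dominated by a third, and (F2) is preserved by pull-back once $W$ is enlarged. So we may assume that both bundles live on the same $Y_m$ over $X\setminus W$. Let $R=\sum p_iD_i$, with $p_i\in\frac1m\Z$, be the least divisor such that $E\subset E'(R)$ there. The inclusion is nonzero on the general fibre of each $\cD_i$, where $E$ and $E'$ are semistable of degree zero. Hence $\deg R\cdot D_i\geq0$ for all $i$, and negative definiteness gives $R\leq0$. By symmetry,
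\begin{equation}\label{unique}
E=E'\quad\text{over }X\setminus W .
\end{equation}
The group $H_{2n-4}(X,\Q)$ injects into the Borel--Moore homology of $X\setminus W$, so the classes are well defined. Finally, $mc_1(G)$ and $2m^2\ch_2(G)$ are integral by the parabolic formula. \qed

\section{Estimates for quasi-psh functions}

In this section $(Y,E)$ is an arbitrary model. Norms of derivatives, the trace $\Lambda$ and integrals of functions refer to $\omega$. For $U\subset X$ we put $U_0=U\cap X_0$. We write $u\in H^1$ if $u$ and $\nabla u$ are square integrable. We fix a smooth decreasing function $\theta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $\olog$ be a Hermitian form on $X_0$ comparable in charts to $\omega_Y+\sum_{j\leq k}i\,dy_j\wedge d\bar y_j/|y_j|^2$. Then $\omega\leq C\omega_Y$, $\pm\ddc t\leq C\omega_Y$ and $dt\wedge d^ct\leq C\olog$. For all $k\geq0$ and $p=1,2$ we have
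\begin{equation}\label{logint}
\int_{X_0}t^k\,\olog\wedge\omega^{n-1}<\infty,\qquad
\int_{t<T}\olog^p\wedge\omega_Y^{n-p}\leq CT^p .
\end{equation}
The second bound is immediate in polar coordinates. For the first, note as in \cite[\S5]{C+} that the smooth form $dy_j\wedge d\bar y_j\wedge f^\star\omega^{n-1}$ vanishes on $(y_j=0)$, because $\dim Z\leq n-2$.

In particular $t\in H^1$ and $\|\nabla\theta(t/T)\|_{L^2}\to0$ as $T\to\infty$. Truncating and then cutting off, we see that any locally Lipschitz function in $H^1$ is an $H^1$-limit of Lipschitz functions vanishing near $Z$. This justifies the integrations by parts in the next lemma.

\begin{lemma}\label{sub}
Let $u\geq0$ be locally Lipschitz on $U_0$, with $\ddc u\geq-g\omega$, where $g\geq0$ is continuous and square integrable on $U_0$. Then the following hold in a neighbourhood of each $x\in U$.
\begin{enumerate}
\item[\rm(a)] $u\in H^1$.
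\item[\rm(b)] If $\Lambda\ddc u\geq-Ct$, then $u$ is bounded.
\item[\rm(c)] Embed $(X,x)$ in $(\CC^N,0)$, with coordinates $(z',z'')\in\CC^{n-2}\times\CC^{N-n+2}$. Put $\ell=-\log|z''|^2$ and $w=e^\ell/\ell$. Then $w|\nabla u|^2+w^2u^2$ is integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (c) we may replace $\omega$ by the Euclidean metric of a local embedding. Let $\Delta_0$ denote the Riemannian Laplacian of a complex submanifold of $\CC^N$.

(a) We use the slicing argument of Bando and Siu \cite{BS}. Choose generic linear coordinates. Then $x=0$ is isolated in $(Z\cup\{0\})\cap \varpi^{-1}(0)$ for each coordinate projection $\varpi:\CC^N\to\CC^{n-1}$. For suitable small $R$ and $\delta$, the sets
\[
X\cap\{R/2\leq|z|\leq R,\ |\varpi(z)|\leq\delta\}
\]
are compact in $X_0$. Let $M$ bound $u$ on all of them, and put $v=\max(u-M,0)$.

For almost every $a$ with $|a|<\delta$, the slice $C_a=X\cap \varpi^{-1}(a)\cap\{|z|<R\}$ is a smooth curve that avoids $Z$, or is empty. On it $v$ has compact support and $\Delta_0v\geq-Cg$. Thus $\|\nabla v\|^2\leq C\|g\|\,\|v\|$ in $L^2(C_a)$. Integrating $v^2\Delta_0|z|^2=4v^2$ by parts gives $\|v\|\leq R\|\nabla v\|$. Hence
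\[
\int_{C_a}\big(dv\wedge d^cv+v^2\omega\big)\leq C\int_{C_a}g^2\omega,
\]
with $C$ independent of $a$. Integrate in $a$ and sum over $\varpi$. The pull-backs of the volume form of $\CC^{n-1}$ add up to a multiple of $\omega^{n-1}$, so $v\in H^1$ near $x$. In particular $u\in L^2$.

It remains to treat the set where $u\leq M$. Test the inequality $\Delta_0u\geq-Cg$ against $\zeta^2u_M$, where $u_M=\min(u,M)$ and $\zeta$ is a fixed cut-off at $x$ multiplied by $\theta(t/T)$. This gives
\[
\int\zeta^2|\nabla u_M|^2\leq CM\int g+2M\int\zeta|\nabla\zeta|\,\big(|\nabla u_M|+|\nabla v|\big).
\]
Since $\nabla\zeta$ is bounded in $L^2$, letting $T\to\infty$ shows that $u_M\in H^1$.

(b) The manifold $U_0$ is minimal in $\CC^N$, so the Sobolev inequality of Michael and Simon \cite{MiS} holds on it. It also holds for the equivalent metric $\omega$, and by density for $H^1$ functions with compact support in $U$. The function $u\in H^1$ is a weak subsolution with right-hand side in every $L^p$, $p<\infty$. Moser iteration bounds it.

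(c) Put $\sigma=|z''|^2+\ep$, $\lambda=-\log\sigma$ and $w_\ep=1/(\sigma\lambda)$. We work where $\lambda\geq4$. On $X_0$ we have $\Delta_0|z|^2=4n$ and $\Delta_0|z_j|^2\leq4$. So $\Delta_0\sigma\geq8$, and also $|\nabla\sigma|^2\leq4\sigma$. As a function of $\sigma$, the weight $w_\ep$ is decreasing and convex. Therefore
\[
\Delta_0w_\ep\leq8w_\ep'+4\sigma w_\ep''=\sigma^{-2}\big(-4\lambda^{-2}+8\lambda^{-3}\big)\leq-2w_\ep^2 .
\]
Let $\zeta$ be the fourth power of a cut-off function at $x$, so that $|\nabla\zeta|^2\leq C\zeta^{3/2}$. Test $\Delta_0u\geq-Cg$ against $\zeta^2w_\ep u$, and integrate the term $\zeta^2u\nabla u\cdot\nabla w_\ep$ by parts. We get
\[
\int\zeta^2\big(w_\ep|\nabla u|^2+w_\ep^2u^2\big)\leq C\int\Big(\zeta^2w_\ep ug+\zeta|\nabla\zeta|\big(w_\ep u|\nabla u|+u^2|\nabla w_\ep|\big)\Big).
\]
We have $|\nabla w_\ep|\leq Cw_\ep\sigma^{-1/2}$ and $w_\ep\leq\sigma^{-1}$. By Cauchy--Schwarz, the left side is then at most $C\int(g^2+u^2|\nabla\zeta|^2/\sigma)$. Finally, for every $\delta>0$,
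\[
|\nabla\zeta|^2/\sigma\leq C(\zeta w_\ep)^{3/2}\leq\delta\,\zeta^2w_\ep^2+C_\delta .
\]
After absorbing the first term, we obtain the bound $C\int(g^2+u^2)$, uniformly in $\ep$. Fatou's lemma concludes the proof.
\end{proof}

A \emph{Finsler weight} over $U_0$ is a locally Lipschitz function $\Phi$ on the complement of the zero section of $E|_{U_0}$, such that $\Phi(\lambda\xi)=\Phi(\xi)+\log|\lambda|^2$. In inequalities on the total space, forms on the base are pulled back.

\begin{lemma}\label{compare}
Let $\Phi$ be a Finsler weight with $\ddc\Phi\geq-Ct\omega$, and let $h$ be a metric of finite energy. Then
\[
u(x):=\max\Big(0,\ \max_{\xi\in E_x\setminus0}\big(\Phi(\xi)-\log|\xi|_h^2\big)\Big)
\]
satisfies the hypothesis of Lemma \ref{sub}. If $|\Lambda\Theta_h|$ is bounded, it also satisfies the hypothesis of part {\rm(b)}.
\end{lemma}

\begin{proof}
Fix $x_0\in U_0$ and a holomorphic frame that is $h$-normal at $x_0$. The inner maximum may be taken over the compact family of sections $\xi$ with constant coefficients of norm one. At $x_0$ they satisfy $-\ddc\log|\xi|^2_h=\langle\Theta_h\xi,\xi\rangle$. Hence the inequalities
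\[
\ddc u\geq-C(t+|\Theta_h|)\,\omega,\qquad\Lambda\ddc u\geq-C(t+|\Lambda\Theta_h|)
\]
hold up to an arbitrarily small error on a small enough neighbourhood of $x_0$. Indeed they hold there for each member of the family, and they are preserved by taking suprema. As $x_0$ is arbitrary, they hold on $U_0$.
\end{proof}

By \eqref{omY}, this lemma applies to $\Phi=\log|\xi|^2_{h_E}-Mt$ for large $M$. It also applies to the dual bundle. With $|s|^2:=\Tr s^2$, we obtain the following.

\begin{cor}\label{rough}
If $h=h_E\exp(s)$ has finite energy, then $|s|\leq v$ for a locally Lipschitz function $v\in H^1(X_0)$. If moreover $|\Lambda\Theta_h|$ is bounded, then $|s|\leq Ct$. \qed
\end{cor}

\section{A barrier on a flat model}

\begin{proposition}\label{barrier}
Let $(Y,E)$ be a flat model and let $x\in Z\setminus W$. For a small neighbourhood $U$ of $x$, there is a Finsler weight $\Phi$ over $U_0$ such that
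\[
\ddc\Phi\geq-Ct\,\omega,\qquad-C(\log t)^2\leq\Phi(\xi)-\log|\xi|^2_{h_E}\leq0 .
\]
\end{proposition}

\begin{proof}
Take $U$ relatively compact in an open set over which the filtrations of (F2) exist. Choose ambient coordinates with $Z=(z''=0)$. Put $t_i=-\log|\sigma_i|^2\geq0$, where $\sigma_i$ is the canonical section of $\cO(\cD_i)$. For large $t$ we have $ct\leq\max_it_i\leq Ct$. Below, $\ep>0$ is small and the constants do not depend on it.
\smallskip

\noindent$\bullet$ \emph{Near one divisor.} Split the filtration of $E|_{\cD_i}$ smoothly, as $\bigoplus_jQ_j$, where $Q_1$ is the smallest subbundle. Let $k_j$ be the fibrewise flat metric on $Q_j$. Extend the splitting and the metrics smoothly to a neighbourhood of $\cD_i$. We rescale them as one does for numerically flat bundles \cite{DPS}:
\[
h_\ep=\bigoplus_j\ep^{-2j}k_j .
\]
On $\cD_i$ this multiplies the extension forms by positive powers of $\ep$. Thus for $\tau$ tangent to $\cD_i$,
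\[
|\Theta_{h_\ep}(\tau,\bar\tau)|_{h_\ep}\leq C\big(\ep|\tau|^2+|\tau|\,|dz'(\tau)|\big),
\]
where $|\tau|$ is measured with $\omega_Y$. In a whole neighbourhood, $h_\ep$, its inverse and their derivatives of order $\leq3$ are bounded by powers of $1/\ep$. So in a chart where $\cD_i=(y_1=0)$, the same estimate holds for all vectors $\tau$ after adding $C\ep^{-N}(|\tau|\,|dy_1(\tau)|+|y_1|\,|\tau|^2)$, for some fixed $N$. It follows that
\[
\ddc\log|\xi|^2_{h_\ep}\geq-C\Big(\ep\,\omega_Y+\ep^{-1}\omega+\ep^{-2N-1}\big(i\,dy_1\wedge d\bar y_1+|y_1|^2\omega_Y\big)\Big).
\]
On the other hand, $\ddc e^{-t_i}\geq c\,i\,dy_1\wedge d\bar y_1-C|y_1|^2\omega_Y$. Put $L_\ep=(2N+2)\log(1/\ep)$. For a large constant $C'$, the weight
\[
\phi_i:=\log|\xi|^2_{h_\ep}+C'\ep^{-2N-1}e^{-t_i}
\]
therefore satisfies, on the tube $(t_i>L_\ep)$,
\begin{equation}\label{tube}
\ddc\phi_i\geq-C(\ep\,\omega_Y+\ep^{-1}\omega),\qquad\big|\phi_i-\log|\xi|^2_{h_E}\big|\leq C\log(1/\ep).
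\end{equation}

\noindent$\bullet$ \emph{Gluing the divisors.} On the set $\big(t>C_1\ep^{-1}\log_2(1/\ep)\big)$ define
\[
\Phi_\ep:=\max_{i\,:\,t_i>L_\ep}\big(\phi_i+\ep t_i\big)-M\ep t .
\]
If $C_1$ is large, \eqref{tube} shows that the term with the greatest $t_i$ is present and exceeds every term with $t_i\leq L_\ep+1$. So terms appear and disappear only where they do not affect the maximum. We have $\ddc t_i\geq-C\omega_Y$ and $-\ddc t=\omega_Y-C_0\omega$ on $X_0$. Also $\log(1/\ep)\leq\ep t$ on our set. For large $M$ we conclude that
\begin{equation}\label{scale}
\ddc\Phi_\ep\geq-C\ep^{-1}\omega\geq-Ct\,\omega,\qquad-C_2\,\ep t\leq\Phi_\ep-\log|\xi|^2_{h_E}\leq0 .
\end{equation}

\noindent$\bullet$ \emph{Gluing the scales.} Put $T_k=C_1k2^k$, fix a large $k_0$, and shrink $U$ so that $t>T_{k_0}$. Define
\[
\Phi:=\max_{k\geq k_0\,:\,t>T_k}\big(\Phi_{2^{-k}}-5C_1C_2k^2\big).
\]
This maximum is locally finite. Let $k>k_0$. Where $T_k<t<2T_k$, \eqref{scale} gives $\Phi_{2^{-k+1}}\geq\Phi_{2^{-k}}-4C_1C_2k$. So there the $k$-th term is smaller than the preceding one. Hence $\Phi$ is locally Lipschitz and $\ddc\Phi\geq-Ct\omega$. The upper bound for $\Phi$ is clear. Where $T_k<t\leq T_{k+1}$, the $k$-th term gives $\Phi-\log|\xi|^2_{h_E}\geq-Ck^2$, and $k\leq\log_2t$.
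\end{proof}

\section{Proof of Theorems \ref{HE} and \ref{CW}}

\subsection{The Bott--Chern form}
For the moment let $(Y,E)$ be any model, and let $h=h_E\exp(s)$ have finite energy. Put $g=1+|\Theta_h|\in L^2$. We use the pointwise form of the convexity of Donaldson's functional \cite{Do}. For $0\leq\tau\leq1$ let $h_\tau=h_E\exp(\tau s)$, and set
\[
\beta_\tau=\Tr(s\,\Theta_{h_\tau})+\frac\tau2\,\ddc|s|^2,\qquad B=\int_0^1\beta_\tau\,d\tau,\qquad P=\beta_1-\beta_0 .
\]
From $\frac{d}{d\tau}\Theta_{h_\tau}=\frac i{2\pi}\dbar D'_\tau s$ and the Bianchi identity we get, on $X_0$,
\begin{equation}\label{BC}
\ch_2(h)-\ch_2(h_E)=-\ddc B,\qquad\frac{d\beta_\tau}{d\tau}=\frac i{2\pi}\Tr(D'_\tau s\wedge\dbar s)\geq0 .
\end{equation}
The sign holds because $D'_\tau s$ is the $h_\tau$-adjoint of $\dbar s$. Thus $0\leq B-\beta_0\leq P$. For a suitable $C$, the positive form $\wh P:=P+C|s|\,\omega_Y$ then satisfies
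\begin{equation}\label{sandwich}
\pm B\leq\wh P\leq C'|s|\,(g\,\omega+\omega_Y)+\tfrac12\ddc|s|^2 .
\end{equation}
We have $\dbar|s|^2=2\Tr(s\,\dbar s)$ and $|\dbar s|^2_{h_\tau}\geq e^{-2\tau|s|}|\dbar s|^2_{h_E}$. So \eqref{BC} also gives
\begin{equation}\label{lower}
\Lambda P\geq c\,\big|\nabla|s|\big|^2,\qquad\Lambda P\geq\frac{c\,|D's|^2_{h_E}}{1+|s|}.
\end{equation}

\begin{lemma}\label{L1}
The forms $\wh P$ and $B$ have coefficients in $L^1(X_0,\omega)$.
\end{lemma}

\begin{proof}
Take $v\geq|s|$ as in Corollary \ref{rough}. Since $t\in H^1$, \eqref{omY} gives $\int\psi\,\Lambda\omega_Y\leq C\|\psi\|_{H^1}$ for Lipschitz functions $\psi\geq0$ with compact support in $X_0$. By density and Fatou's lemma, $\int v\,\Lambda\omega_Y<\infty$.

Put $\chi=\theta(t/T)\,\theta(v/M)$. Multiply the trace of \eqref{sandwich} by $\chi^2$ and integrate by parts:
\[
\int\chi^2\Lambda\wh P\leq C+C\int\chi\,v\,|\nabla\chi|\,\big|\nabla|s|\big| .
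\]
By \eqref{lower} and Cauchy--Schwarz,
\[
\int\chi^2\Lambda\wh P\leq C+C\int v^2|\nabla\chi|^2\leq C+C\frac{M^2}{T^2}\int|\nabla t|^2+C\int|\nabla v|^2 .
\]
Let $T\to\infty$, and then $M\to\infty$.
\end{proof}

The forms $\ch_2(h)$ and $\ch_2(h_E)$ also have $L^1$ coefficients. The current defined by the second is $f_\star\ch_2(h_E)$, which is closed. So we must extend the first identity in \eqref{BC} across $Z$. From now on the model is flat.

\subsection{Crossing codimension two}
Let $x\in Z\setminus W$. Choose coordinates with $Z=(z''=0)$, and let $\ell$ and $w$ be as in Lemma \ref{sub}(c). All integrals in this subsection are taken over a small neighbourhood of $x$.

The ideal of $Z$ is invertible on $Y$. So $\ell$ is comparable to $t$, and on $X_0$
\begin{equation}\label{ell}
0\leq-\ddc\ell\leq C\omega_Y,\qquad d\ell\wedge d^c\ell\leq C\olog,\qquad d\ell\wedge d^c\ell-\ddc\ell=e^\ell\ddc|z''|^2 .
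\end{equation}
Since $(\ddc|z'|^2)^{n-1}=0$, we have $\omega^n\leq C(\ddc|z''|^2)^2\wedge\omega^{n-2}$. Since $(d\ell\wedge d^c\ell)^2=0$, it follows that $e^{2\ell}\omega^n\leq C\olog\wedge\omega_Y^{n-1}$. By \eqref{logint},
\begin{equation}\label{vol}
\int e^{2\ell}\ell^{-b}\,\omega^n<\infty\qquad\text{for all }b>1 .
\end{equation}

Apply Proposition \ref{barrier} and Lemma \ref{compare} to $E$ and to $E^\star$. We get functions $u_1,u_2$ as in Lemma \ref{sub}, with
\begin{equation}\label{fine}
|s|\leq C\big(u_1+u_2+(\log t)^2\big)\leq v:=C'\big(u_1+u_2+\ell^{1/3}\big).
\end{equation}
Lemma \ref{sub}(c), \eqref{vol} and the bound $|\nabla\ell|^2\leq Ce^\ell$ give
\begin{equation}\label{rellich}
\int\big(w^2v^2+w|\nabla v|^2\big)<\infty .
\end{equation}

As cut-off functions we use $\chi_T=\max(1-\ell/T,0)^3$. They are psh and of class $C^2$, they vanish near $Z$, and they increase to $1$ on $X_0$. By \eqref{ell},
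\begin{equation}\label{cut}
\begin{gathered}
d\chi_T\wedge d^c\chi_T\leq\tfrac32\,\ddc\chi_T,\qquad
\ddc\chi_T\leq C\big(T^{-2}\olog+T^{-1}\omega_Y\big),\\
\ddc\chi_T\leq C\kappa_T\,w\,\omega,\qquad\text{where }\kappa_T:=(\ell/T)\,\mathbf 1_{\{\ell<T\}} .
\end{gathered}
\end{equation}
Note that $0\leq\kappa_T\leq1$ and that $\kappa_T\to0$ pointwise. Let $\Omega_T=\ddc\chi_T\wedge\omega^{n-2}$. This form is closed and positive, and vanishes near $Z$.

\begin{lemma}\label{residue}
For every cut-off function $\zeta\geq0$ supported near $x$, we have $\int\zeta\,\wh P\wedge\Omega_T\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Insert $|s|\leq v$ and $\omega_Y=C_0\omega-\ddc t$ in \eqref{sandwich}. Integrate by parts once in the term containing $\ddc t$, and twice in the term containing $\ddc|s|^2$. This gives
\[
\int\zeta\,\wh P\wedge\Omega_T\leq C\int\kappa_T\,w\,(vg+v^2)+C\,\Big|\int d(\zeta v)\wedge d^ct\wedge\Omega_T\Big| .
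\]
The first term tends to zero by \eqref{rellich} and dominated convergence. By Cauchy--Schwarz and \eqref{cut}, the square of the second is at most
\[
C\int\kappa_T\,w\,|\nabla(\zeta v)|^2\ \cdot\int_{t<CT}\olog\wedge\big(T^{-2}\olog+T^{-1}\omega_Y\big)\wedge\omega_Y^{n-2}.
\]
The first factor tends to zero by \eqref{rellich}. The second is bounded by \eqref{logint}.
\end{proof}

Let $\eta$ be a smooth $(n-2,n-2)$-form supported where $\zeta=1$. We may test \eqref{BC} against $\chi_T\eta$. The inequality $\pm B\leq\wh P$, Cauchy--Schwarz and the first bound in \eqref{cut} show that
\[
\Big|\int B\wedge\big(\ddc(\chi_T\eta)-\chi_T\,\ddc\eta\big)\Big|\leq C\int\zeta\,\wh P\wedge\Omega_T+C\Big(\int\zeta\,\wh P\wedge\Omega_T\Big)^{\frac12}\Big(\int\Lambda\wh P\Big)^{\frac12}.
\]
This tends to zero by Lemmas \ref{L1} and \ref{residue}. Hence \eqref{main} holds on $X\setminus W$.

\subsection{Crossing codimension three}
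Only integrability is needed here. The first step below is the argument of \cite[\S4]{GP}, a case of Federer's support theorem. The second is its analogue for $\ddc$.

Put $\Xi=\ch_2(h)-\ch_2(h_E)$ and $R=\Xi+\ddc B$. The currents $d\Xi$ and $R$ are supported in $W$. By descending induction on the dimension, it is enough to show that they vanish near a smooth point of $W$. Choose ambient coordinates in which $W=(y=0)$, where $y$ is a part of the coordinates. At most $n-3$ coordinates remain.

Suppose that the coefficients of a test form $\eta$ are $O(|y|)$. Then $d(\theta(|y|/\ep)\eta)$ is uniformly bounded, and its support shrinks to $W$. Since $\Xi\in L^1$, we get $\langle d\Xi,\eta\rangle=0$. Now every monomial of degree $2n-5$ contains some $dy_j$ or $d\bar y_j$, and
\[
dy_j\wedge\eta'=d(y_j\eta')-y_j\,d\eta' .
\]
The current $d\Xi$ kills both terms. Thus $d\Xi=0$. Being of pure type, $R$ is then $\partial$- and $\dbar$-closed.

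In the same way, since $\Xi$ and $B$ are in $L^1$, the current $R$ kills the test forms with coefficients $O(|y|^2)$. Every monomial of type $(n-2,n-2)$ can be written $dy_j\wedge d\bar y_k\wedge\eta'$. Modulo $\partial$-exact and $\dbar$-exact test forms, it equals $\pm y_j\bar y_k\,\partial\dbar\eta'$. Hence $R=0$, which proves \eqref{main}.

Applying \eqref{main} to $\det E$ and $\det h$ gives the statement for $c_1^2$, and so for $\Delta$.

\subsection{End of the proof}
Assume that $|\Lambda\Theta_h|$ is bounded. Then $u_1$ and $u_2$ in \eqref{fine} are bounded, by Lemmas \ref{compare} and \ref{sub}(b). This proves (ii).

For (iii), use Rossi's model, with $h_E=h_{\cF,0}$. Corollary \ref{rough} gives $|s|\leq Ct$. The function $\psi=t^{k+1}\theta(t/T)$ satisfies $|\Lambda\ddc\psi|\leq Ct^{k+1}\Lambda\olog$, uniformly in $T$. By \eqref{lower} and the definition of $P$,
\[
c\int\theta(t/T)\,t^k|D's|^2\leq\int\psi\,\Lambda P\leq\int\Big(C\psi\,|s|\,\Lambda\omega_Y+\tfrac12|s|^2\,|\Lambda\ddc\psi|\Big)\leq C\int t^{k+3}\Lambda\olog .
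\]
The last integral is finite by \eqref{logint}. This completes the proof of Theorem \ref{CW}.

Finally, pair the formula for $\Delta(h)$ with $\omega^{n-2}$, and use the pointwise identity
\[
n(n-1)\,\Delta(h)\wedge\omega^{n-2}=r\big(|\Theta_h^\circ|^2-|\Lambda\Theta_h^\circ|^2\big)\,\omega^n .
\]
For a Hermite--Einstein metric $\Lambda\Theta^\circ_h=0$, and Theorem \ref{HE} follows. \qed

\begin{remark}
The estimate (ii) is local, and in the local statement the error cannot be replaced by a constant. Let $X$ be the cone over a projectively normal curve. Let $E$ be the pull-back, to the blow-up of the vertex, of a semistable bundle $V$ of degree zero that is not polystable. Suppose that $h$ has finite energy and bounded mean curvature near the vertex, and is uniformly equivalent to $h_E$. By the interior estimates of \cite{BS}, its dilates subconverge to a flat metric on the punctured cone, uniformly equivalent to the pull-back of a metric on $V$. On each ray $\CC^\star$, the squared norm of a vector of $V$ is bounded and subharmonic, hence constant. So $V$ has a flat Hermitian metric, a contradiction.

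We do not know whether $(\log t)^2$ can be replaced by $\log t$, and we make no claim about exact exponents along $W$.
\end{remark}

\section{Applications: proof of Corollary \ref{appl}}

\noindent$\bullet$ \emph{Proof of} (1). Theorem \ref{HE}(i) gives the inequality, and shows that $\Theta_h^\circ=0$ in case of equality. Conversely, a projectively flat metric induces a flat metric on $\End E$ over $X_0$, and this metric has finite energy. Since $\ch_2(\End E)=-\Delta(E)$, formula \eqref{main} for $\End E$ gives $\Delta(\cF)\cdot[\omega]^{n-2}=0$.
\medskip

\noindent$\bullet$ \emph{Proof of} (2). Enlarge $W$ so that $X\setminus W$ is an orbifold, with charts \'etale over $X_{\rm reg}$, on which $\cF$ is an orbifold bundle. Replace $m$ by a multiple of itself that is divisible by the orders of the local groups. Then the uniformising covers become trivial on the complement of $D$ in each chart of $Y_m$. By Riemann's extension theorem, $Y_m\to X$ lifts over $X\setminus W$ to a morphism of orbifolds. The pull-back of $\cF$ has finite monodromy on the fibres, so it is semistable of degree zero on them. The proof of \eqref{unique} identifies it with $E$. The classes in question therefore agree on $H^{2n-4}_c(X\setminus W,\Q)=H^{2n-4}(X,\Q)$.
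\medskip

\noindent$\bullet$ \emph{Proof of} (3). Let $\alpha$ be a product of $n-2$ classes of nef line bundles. By \cite[Theorem 0.4]{La}, the value of Langer's discriminant on $\alpha$ is
\[
\inf_{p,\,G}\ \frac{\Delta(G)\cdot p^\star\alpha}{\deg p}.
\]
Here $p:V\to X$ is an alteration from a projective manifold. The vector bundle $G$ on $V$ is required to have, as reflexive direct image on the Stein factorisation of $p$, the reflexive pull-back of $\cF$.

Take a Kawamata cover of $\wh X$ on which every $D_i$ becomes divisible by $m$, and blow it up. This gives an alteration $V$ that maps to the orbifold $Y$. The pull-back $E_V$ of $E$ is an admissible $G$, and its value is $\Delta(\cF)\cdot\alpha$. We show that no other pair $(V,G)$ has a smaller value.

Pulling back by a further alteration does not change the value. So we may assume that $V$ maps to $Y$, and that the prime divisors with $(n-2)$-dimensional image in $X$ are smooth. The bundles $G$ and $E_V$ agree outside a set whose image in $X$ has codimension at least two. Divisors with image of dimension $<n-2$ do not contribute to $\ch_2\cdot\, p^\star\alpha$. On the components of the general fibres of the other exceptional divisors, $E_V$ is a successive extension of flat Hermitian bundles. This follows from (F2) if the image lies in $Z$; otherwise $E_V$ is trivial on them.

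Hence Lemma \ref{bound} applies, with $b=0$, to $G^0=(\End E_V)^{\otimes k}$. We use it successively over the finitely many sets $S$ involved, noting that $\alpha\cdot[S]\geq0$. Since $\ch_2\big((\End G)^{\otimes k}\big)=-kr^{2k-2}\Delta(G)$, we obtain
\[
k\,r^{2k-2}\big(\Delta(E_V)-\Delta(G)\big)\cdot p^\star\alpha\leq C\,r^{2k},
\]
with $C$ independent of $k$. Letting $k\to\infty$ gives $\Delta(G)\cdot p^\star\alpha\geq\Delta(E_V)\cdot p^\star\alpha$. So the infimum is attained and equals $\Delta(\cF)\cdot\alpha\in m^{-2}\Z$. By multilinearity, the two discriminants agree on all line bundles. \qed

\end{document}
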